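\documentclass[envcountsame,envcountsect]{llncs}
\usepackage{amsmath,amssymb,framed,fullpage}
\newcommand{\eps}{\epsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}

\begin{document}
\title{How to Slide a Window over Any Monotone Norm}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}
\maketitle

\begin{abstract}
Which quantities that can be approximated on an insertion-only stream can also be approximated on a sliding window? The known general reductions either assume a property such as smoothness or lose a factor of $2$ in the approximation.

We answer the question for all monotone norms. If such a norm has a constant-factor or $(1+\eps)$-approximation with $S$ bits on insertion-only streams, then the same factor, up to $1+\eps$, is achievable on sliding windows with $\tilde O(S^2/\eps^2)$ bits. The given algorithm is used as a black box, and need not be a linear sketch or be mergeable. The reduction also finds the heavy hitters with respect to the norm.

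The square is necessary. We construct a norm on $\R^u$ that has a $(1+\eps)$-approximation with $\tilde O(\sqrt u/\eps^2)$ bits on insertion-only streams, but needs $\Omega(u)$ bits on sliding windows even for a $1.99$-approximation.

Finally, expirations cannot be replaced by deletions. We construct a monotone norm that takes polylogarithmic memory on insertion-only streams and on sliding windows, and polynomial memory on streams with deletions.
\end{abstract}

\section{Introduction}

A stream of elements from $[u]=\{1,\dots,u\}$ defines a \emph{frequency vector} $x$, where $x_i$ counts the occurrences of $i$. Three models differ in which occurrences are counted. In the \emph{insertion-only} (or unbounded) model, all of them are. In the \emph{sliding window} model~\cite{DGIM02}, only the $N$ most recent ones are. In the \emph{turnstile} model, the stream may also delete earlier occurrences explicitly. In each model the goal is to approximate a function of $x$ with little memory.

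How these models are related is a question from the Kanpur list of open problems~\cite{IITK06}. It motivated Braverman, Gelles and Ostrovsky~\cite{BGO14}, who showed that $L_2$-heavy hitters can be found on sliding windows with polylogarithmic memory, as they can on insertion-only streams. Their algorithm, like many others, rests on the \emph{smoothness} of $L_2$~\cite{BO07}: two suffixes of the stream whose norms are close will have close norms forever.

We study the question for all norms in which an additional element cannot decrease the value.

\begin{definition}
A norm on $\R^u$ is \emph{monotone} if $\|x\|\le\|y\|$ whenever $|x_i|\le|y_i|$ for all $i$.
\end{definition}

This class contains the $L_p$, Orlicz, top-$k$ and cascaded norms, and it is closed under sums, maxima and composition. It also contains $\max_{F\in\mathcal F}\sum_{i\in F}|x_i|$ for every set family $\mathcal F$ that covers $[u]$. So it includes the optimum of weighted maximization problems such as matching, cut and constraint satisfaction, where the weight of an element is its frequency.

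Monotone norms need not be smooth. Take $\|x\|=\max(|x_1|,|x_2|+|x_3|)$, and a stream of $n$ twos followed by $n$ ones. The whole stream and its second half both have norm $n$. After $n$ threes arrive, the two suffixes have norms $2n$ and $n$. The best general reduction, due to Krauthgamer and Reitblat~\cite{KR22}, loses this factor of $2$: it turns a $D$-approximation into a $(2+\eps)D^2$-approximation.

\medskip\noindent\textbf{Our Results.}
We show that no assumption on the norm is needed, and that the approximation factor can be preserved. Below, $\tilde O$ hides logarithmic factors (see Section~\ref{sec:notation}).

\begin{theorem}\label{thm:main}
Let $D\ge1$ and $0<\eps\le 1$. Suppose that a monotone norm has a $D$-approximation with $S$ bits on insertion-only streams of length at most $2\lceil 20D^3/\eps\rceil N$. Then it has a $(1+\eps)D$-approximation on sliding windows of size $N$ with $\tilde O(S^2D^6/\eps^2)$ bits.
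\end{theorem}

A sliding window algorithm also handles insertion-only streams of length $N$. Hence \emph{a monotone norm has $(1+\eps)$-approximations with polylogarithmic memory on sliding windows if and only if it has them on insertion-only streams}. Whenever it does, its heavy hitters can also be found on sliding windows with polylogarithmic memory (Theorem~\ref{thm:hh}).

The exponent $2$ in Theorem~\ref{thm:main} is optimal.

\begin{theorem}\label{thm:square}
For every constant $\eta>0$ and infinitely many $u$, there is a monotone norm on $\R^u$ with the following properties. For every $\eps\in(0,1)$ it has a $(1+\eps)$-approximation with $\tilde O(\sqrt u/\eps^2)$ bits on insertion-only streams. Every $(2-\eta)$-approximation on sliding windows of a certain size $N=\Theta(u)$ needs $\Omega(u)$ bits.
\end{theorem}

So there is a sharp threshold for norms that have $(1+\eps)$-approximations with $S$ bits. On sliding windows, any factor above $2$ costs $\tilde O(S)$ bits by~\cite{KR22}, and any constant factor between $1$ and $2$ costs $\tilde\Theta(S^2)$ bits in the worst case.

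One might try to prove Theorem~\ref{thm:main} by first converting the given algorithm into one that supports deletions, such as a linear sketch. Our third result rules this out.

\begin{theorem}\label{thm:turnstile}
There is a constant $\eta>0$ such that, for infinitely many $u$, some monotone norm on $\R^u$ has the following properties. For every $\eps\in(0,1)$ it has a $(1+\eps)$-approximation with $poly(\eps^{-1},\log u,\log N)$ bits, both on insertion-only streams of length $N$ and on sliding windows of size $N$. Every $(1+\eta)$-approximation in the turnstile model needs $u^{1/5-o(1)}$ bits, even on streams of length at most $u$ whose frequencies stay in $\{0,1\}$.
\end{theorem}

For monotone norms, then, expirations cost at most a square, while deletions can cost exponentially.

\medskip\noindent\textbf{A Broader Perspective.}
Our algorithm cuts the stream into blocks, each negligible in norm compared with everything that follows it. The difficulty is to bound the number of blocks. Earlier work does this through the geometry of the particular function, and for an arbitrary norm there is no such bound: for $L_\infty$ the number can be linear in $N$.

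We obtain the bound from the \emph{existence of the insertion-only algorithm}. If some stream produces many blocks, then copies of these blocks form a hard instance of multiparty set disjointness, and the algorithm must use much memory. An $S$-bit algorithm thus certifies that $\tilde O(S)$ blocks always suffice. In this way a communication lower bound proves a memory upper bound.

Once the stream is partitioned, any other insertion-only algorithm can run on the same partition, as in the semi-smooth method of~\cite{BGO14}. So every problem that tolerates a perturbation of norm $\eps\|x\|$ transfers to sliding windows along with the norm (Theorem~\ref{thm:general}). The argument uses only monotonicity, subadditivity and growth under repetition. It therefore also covers every unitarily invariant norm of a matrix whose rows arrive in the stream. Appendix~\ref{app:axioms} shows that none of the three conditions can be dropped.

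\bigskip\noindent\textbf{Previous Works.}
\paragraph{General reductions.}
Exponential histograms~\cite{DGIM02} handle weakly additive functions, and smooth histograms~\cite{BO07} handle smooth ones. We use the merging rule of the former and the suffix buckets of the latter. Almost-smooth histograms~\cite{KR22} handle monotone subadditive functions with the loss stated above. The framework of Woodruff and Zhou~\cite{WZ21} improves the dependence on $\eps$, but needs a difference estimator designed for the function. A zero-one law is known for sums $\sum_i g(x_i)$~\cite{BOR15}.

\paragraph{Particular norms.}
The bounds of~\cite{BGO14} were improved in~\cite{BGLWZ18,FSW25}. Sliding window $(1+\eps)$-approximations are known for symmetric norms~\cite{BWZ21}, by opening up the algorithm of~\cite{BBCKY17}, and for Schatten norms of row streams, which are smooth~\cite{KS21}. For these norms the specialized algorithms use less memory than our reduction. Disjointness is the standard source of lower bounds for norms~\cite{AMS99,BJKS04,BBCKY17}, and Andoni, Krauthgamer and Razenshteyn~\cite{AKR18} derive geometric properties of a general norm from the existence of a small sketch. Lemma~\ref{lem:packing} is in the same spirit. What is new is its use to bound the size of a histogram.

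\paragraph{Insertions versus deletions.}
Exponential gaps are known for other tasks, such as estimating the matching size under a promise of bounded arboricity~\cite{CJMM17,AKL17} and answering subset-norm queries~\cite{BKY18}. See~\cite{LNW14,KP20} for the relation between turnstile algorithms and linear sketches. We know of no earlier exponential gap for approximating a single monotone norm. Our construction builds on the addressing functions that separate one-way from simultaneous communication~\cite{BGKL03,BJKS02}. A related idea separates streaming from mergeable computation for a promise problem in~\cite{FMSSS10}.

\section{Preliminaries}

\subsection{Notations}\label{sec:notation}
We write $x(A)$ for the frequency vector of a stream $A$, and $f(A)$ for $f(x(A))$. The substream in positions $a,\dots,b$ is denoted $[a,b]$. An algorithm is a \emph{$D$-approximation} of $f$ if, for every fixed stream and query time, its output satisfies $f\le\hat f\le Df$ with probability at least $2/3$. The median of $O(\log\frac1\delta)$ copies fails with probability at most $\delta$. Memory includes clocks and stored random seeds, but not the description of $f$, which is fixed in advance.

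\begin{definition}\label{def:normlike}
Let $0<\alpha\le1$. A function $f:\mathbb Z_{\ge0}^u\to\R_{\ge0}$ that vanishes only at $0$ is \emph{$\alpha$-norm-like} if
(i) $f(x)\le f(x+y)$,
(ii) $f(x+y)\le f(x)+f(y)$, and
(iii) $f(tx)\ge t^\alpha f(x)$,
for all $x,y$ and all positive integers $t$.
\end{definition}

Monotone norms are $1$-norm-like, and $\sum_ix_i^p$ is $p$-norm-like for $p\le1$. If the elements are nonzero rows of a matrix, then every unitarily invariant norm of the matrix is $\frac12$-norm-like. Indeed, adding rows decreases no singular value, and repeating all rows $t$ times multiplies the singular values by $\sqrt t$.

We scale $f$ so that $1\le f(e_i)\le R$ for every unit vector $e_i$. A nonempty stream of length $n$ then has a value in $[1,Rn]$. The notation $\tilde O$ hides factors polylogarithmic in $u,N,R,D$, in the inverse accuracy and failure parameters, and in the length bound $M$ of an insertion-only stream. The norms that we construct have $R=O(u)$.

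\subsection{Communication bounds and basic sketches}
In \emph{$t$-party disjointness}, $t\ge2$ players hold subsets of $[k]$. They are promised that either the sets are pairwise disjoint, or one index lies in all of them and they are otherwise disjoint. They must decide which case holds.

\begin{theorem}[\cite{CKS03,Gro09,Jay09}]\label{thm:disj}
There is an absolute constant $c\ge1$ such that every randomized protocol for this problem with error $1/3$ communicates at least $k/(ct)$ bits in total.
\end{theorem}

In the \emph{index} problem, Alice holds $k$ bits and sends one message to Bob, who must output the bit at a position known only to him. With error $1/3$ this takes $\Omega(k)$ bits, even if Bob knows all the bits on one side of that position~\cite{MNSW98}.

We use the following algorithms. The first two fail with probability at most $\delta$, and the others are deterministic.
\begin{itemize}
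\item The AMS sketch~\cite{AMS99,AGMS02} has $O(\eps^{-2}\log\frac1\delta)$ counters. It estimates $\|x\|_2$, or $\ip xv$ for any fixed unit vector $v$, within $\eps\|x\|_2$.
\item \textsc{CountSketch}~\cite{CCF02} has $O(b\log\frac u\delta)$ counters and estimates every $x_i$ within $\|x\|_2/\sqrt b$.
\item The Misra--Gries summary~\cite{MG82} has $\lceil1/\eps\rceil$ counters and estimates every $x_i$ within $\eps\|x\|_1$.
\item The majority algorithm~\cite{BM91} keeps one counter and one candidate. If some element forms a strict majority of the stream so far, it is the candidate.
\end{itemize}

\section{From Insertion-Only Streams to Sliding Windows}

\subsection{Small memory implies few significant blocks}
\begin{lemma}\label{lem:packing}
Let $f$ be $\alpha$-norm-like, with an $S$-bit $D$-approximation on insertion-only streams of length at most $M$. Let $y_1,\dots,y_k$ be frequency vectors with sum $y\ne0$, and suppose that $f(y_j)\ge\beta f(y)$ for all $j$, where $0<\beta\le1$. Put $t=\lceil(2D/\beta)^{1/\alpha}\rceil$. If $t\|y\|_1\le M$, then $k\le cSt^2$.
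\end{lemma}
\begin{proof}
We give a protocol for $t$-party disjointness on $[k]$, with $y_1,\dots,y_k$ built into it. Each player in turn feeds the algorithm the elements of $y_j$ for every $j$ in her set, and passes its memory to the next player. The resulting stream has length at most $t\|y\|_1$. Let $z$ be its frequency vector.

If the sets are disjoint, then $z\le y$ coordinatewise, and a correct estimate is at most $Df(y)$. If $j$ lies in all the sets, then $z\ge ty_j$, and a correct estimate is at least $t^\alpha\beta f(y)\ge2Df(y)$. So the last player can announce the answer. The protocol uses at most $tS$ bits, and Theorem~\ref{thm:disj} gives $tS\ge k/(ct)$.
\qed
\end{proof}

The vectors $y_j$ need not have disjoint supports. We can therefore apply the lemma to arbitrary segments of a stream.

\subsection{The sliding window algorithm}
Let $\mathcal A$ be an insertion-only $D$-approximation of $f$. Let $\mathcal B$ be any insertion-only algorithm, for any task. We use $\mathcal A$ to partition the stream and $\mathcal B$ to answer queries.

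It suffices to treat streams of length at most $2N$. To handle longer streams, start a new copy of the algorithm every $N$ steps and discard each copy after $2N$ steps. At most two copies are alive at a time, and one of them has seen the entire window. Figure~\ref{fig:window} describes one copy, where $T$ is its current time.

\begin{figure}[ht]
\begin{framed}
\textbf{ApproxWindow}$(\mathcal A,\mathcal B,\eps,\delta)$
\small
\begin{enumerate}
\item When element $T$ arrives, make $T$ a \emph{checkpoint}. Start for it an instance of $\mathcal B$ and $O(\log\frac N\delta)$ instances of $\mathcal A$, all with fresh coins. Feed the element to the instances of every checkpoint.
\item For each checkpoint $a$, compute the median output of its instances of $\mathcal A$. Let $\tilde f(a,T)$ be the largest such median so far, rounded up to a power of $2$. Record the times and values at which $\tilde f(a,\cdot)$ changes, so that its past values remain available.
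\item\label{step:prune} While some three consecutive checkpoints $a<b<e$ satisfy
\[\tilde f(a,e-1)\le\frac{\eps}{2D}\,\tilde f(e,T),\]
delete $b$ together with its instances and records.
\item On a query, take the first checkpoint inside the window and return the output of its instance of $\mathcal B$.
\end{enumerate}
\end{framed}
\caption{A sliding window algorithm for any norm-like function}\label{fig:window}
\end{figure}

\begin{theorem}\label{thm:general}
Let $f$ be $\alpha$-norm-like, $0<\eps\le1$, $t=\lceil(20D^3/\eps)^{1/\alpha}\rceil$ and $\Lambda=\lceil\log_2(8DRN)\rceil$. Suppose that $\mathcal A$ is an $S$-bit $D$-approximation of $f$ on streams of length at most $2tN$. Then at any fixed time, with probability at least $1-\delta$, the copy of \textbf{ApproxWindow} that answers the query satisfies the following.
\begin{enumerate}
\item[(a)] It returns $\mathcal B(A)$, where the window consists of a prefix $E$ followed by $A$, and $f(E)\le\eps f(A)$.
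\item[(b)] It has had at most $K=2cSt^2\Lambda+2$ checkpoints after each step.
\end{enumerate}
The choice of $A$ is independent of the coins of $\mathcal B$.
\end{theorem}
\begin{proof}
The checkpoints depend only on the stream and the coins of $\mathcal A$, which gives the last claim. For the analysis, imagine that deleted instances keep running. By a union bound over the $O(N^2)$ intervals, with probability $1-\delta$ all the medians are correct. Assume this from now on. Since $f$ is monotone, the running maxima are correct as well, so
\begin{equation}\label{eq:est}
f([a,b])\le\tilde f(a,b)\le2Df([a,b])\qquad\text{for all }a\le b.
\end{equation}

To prove (a), we claim that any two consecutive checkpoints $a<e$ satisfy
\[e=a+1\qquad\text{or}\qquad f([a,e-1])\le\eps f([e,T]).\]
If $e\neq a+1$, they became consecutive in Step~\ref{step:prune}. The inequality held at that time by~\eqref{eq:est}, and since then its right side has not decreased.

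Let the window be $[w,T]$. Positions $1$ and $T$ are checkpoints, so there is a first checkpoint $e\ge w$. Put $A=[e,T]$. If $e=w$, then $E$ is empty. Otherwise the preceding checkpoint $a$ satisfies $a<w<e$, and the claim gives $f(E)\le f([a,e-1])\le\eps f(A)$.

To prove (b), let $s_1<\dots<s_k$ be the checkpoints when Step~\ref{step:prune} ends. For $1\le j<\lceil k/2\rceil$, define the block $Y_j=[s_{2j-1},s_{2j+1}-1]$ and the value $\phi_j=f([s_{2j-1},T])$. The checkpoint $s_{2j}$ could not be deleted, so~\eqref{eq:est} gives $f(Y_j)>\frac{\eps}{4D^2}f([s_{2j+1},T])$. By subadditivity,
\[\phi_j\le f(Y_j)+f([s_{2j+1},T])\le\frac{5D^2}{\eps}f(Y_j).\]
Divide the blocks into classes according to $\lfloor\log_2\phi_j\rfloor$. Since $1\le\phi_j\le2RN$, there are at most $\Lambda$ classes. Fix a class, let $j_0$ be its smallest index, and let $y$ be the sum of the frequency vectors of its blocks. These blocks occupy disjoint positions in $[s_{2j_0-1},T]$. Hence $\|y\|_1\le2N$, and for every $j$ in the class,
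\[f(y)\le\phi_{j_0}\le2\phi_j\le\frac{10D^2}{\eps}f(Y_j).\]
By Lemma~\ref{lem:packing} with $\beta=\eps/(10D^2)$, the class has at most $cSt^2$ blocks. Thus $\lceil k/2\rceil-1\le cSt^2\Lambda$.
\qed
\end{proof}

\smallskip\noindent\textbf{Memory Usage.}
Let a copy abort if it ends a step with more than $K$ checkpoints, or if a value of $\tilde f$ leaves $[1,4DRN]$. Neither happens when~\eqref{eq:est} holds. Each checkpoint then has at most $\Lambda$ records. If $\mathcal B$ uses $S'$ bits on streams of length $2N$, the worst-case memory is
\begin{equation}\label{eq:memory}
O\Big(St^2\Lambda\big(S'+S\log\tfrac N\delta+\Lambda^2\big)\Big)=\tilde O\big(St^2(S+S')\big).
\end{equation}
Each element causes $\tilde O(St^2)$ calls to $\mathcal A$ and $\mathcal B$, so the reduction also preserves efficiency in time.

\begin{proof}[of Theorem~\ref{thm:main}]
Take $\alpha=1$ and $\delta=1/6$, and let $\mathcal B$ be $\mathcal A$ amplified to error $1/6$. By (a), the window $W$ satisfies $f(A)\le f(W)\le(1+\eps)f(A)$. So $(1+\eps)\mathcal B(A)$ lies between $f(W)$ and $(1+\eps)Df(W)$. The memory bound is~\eqref{eq:memory} with $t=O(D^3/\eps)$.
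\qed
\end{proof}

The same proof applies to every $\alpha$-norm-like function, with memory $\tilde O(S^2t^2)$.

\subsection{Extension to heavy hitters in any monotone norm}
Define the \emph{weight} of element $i$ as $h_i=\|x_ie_i\|$. For an $L_p$ norm this is the frequency $x_i$. We show that approximating the norm is enough to find the elements of large weight.

\begin{theorem}\label{thm:hh}
Let $0<\eps,\gamma<1$. Suppose that a monotone norm has an $S$-bit $(1+\eps/8)$-approximation on insertion-only streams of length at most $C(N^{3/2}+N/(\eps\gamma))$, where $C$ is a large enough absolute constant. Then there is a sliding window algorithm with $\tilde O(S^2/(\eps\gamma)^4)$ bits that, with probability $1-\delta$, outputs every $i$ with $h_i\ge(1+\eps)\gamma\|x\|$ and no $i$ with $h_i\le(1-\eps)\gamma\|x\|$. Here $x$ is the frequency vector of the window.
\end{theorem}
\begin{proof}
We first show that every nonzero frequency vector $x$ with $\|x\|_1\le N$ satisfies
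\begin{equation}\label{eq:l2}
\|h\|_2^2\le25cS(1+\ln N)\,\|x\|^2 .
\end{equation}
At most $N$ weights are nonzero. Write the $j$th largest as $\beta\|x\|$, where $j\le N$. If $\beta<N^{-1/2}$, then $\beta^2\le1/j$. Otherwise apply Lemma~\ref{lem:packing} to the $j$ heaviest vectors $x_ie_i$, with $D=2$ and $t=\lceil4/\beta\rceil\le5/\beta\le5\sqrt N$. In both cases $\beta^2\le25cS/j$, and summing over $j$ gives~\eqref{eq:l2}.

Put $\xi=\eps\gamma/8$, and run \textbf{ApproxWindow} with accuracy $\xi$ and $D=2$. Let $\mathcal B$ consist of the amplified norm estimator and a \textsc{CountSketch} of $h$. An occurrence of $i$ adds $\|e_i\|$, rounded down to a multiple of $\xi$, to coordinate $i$ of the sketched vector. Give each of the three components failure probability $\delta/3$.

Now let $x$ and $h$ refer to the window. By~\eqref{eq:l2} applied to $A$, a width of $b=O(S\xi^{-2}\log N)$ makes the sketch error at most $\xi\|x\|$. Rounding changes a weight by at most $\xi h_i\le\xi\|x\|$. Omitting $E$ changes it by at most $\|x(E)\|\le\xi\|x\|$. So we obtain estimates with $|\hat h_i-h_i|\le3\xi\|x\|$ for all $i$.

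The norm estimate $\hat f$ for $A$ is within $\frac\eps8\|x\|$ of $\|x\|$. Output the elements with $\hat h_i\ge\gamma\hat f$. The total error in this comparison is at most $4\xi\|x\|<\eps\gamma\|x\|$, so the output is correct. The memory bound follows from~\eqref{eq:memory}.
\qed
\end{proof}

\section{The Quadratic Overhead Is Necessary}

In this section we prove Theorem~\ref{thm:square}. The norm has $m$ groups of coordinates, ordered by priority, and each group can hold an $m$-bit codeword. The codeword matters only when its group outweighs all the groups of higher priority. An insertion-only algorithm needs to follow only a few groups at a time. On a sliding window, expirations can uncover any of the $m$ groups, so all the codewords must be remembered.

\subsection{The norm}
Fix $0<\eta<1/4$. We prove the theorem with the factor $2-4\eta$, which suffices. Constants in this section may depend on $\eta$. Put $\theta=\eta^2/4$ and $\rho=\theta^2/2$.

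\begin{lemma}\label{lem:code}
For every $m$ there are $\ell,n=\Theta(m)$ and sets $V_\sigma\subseteq[n]$ of size $\ell$, for $\sigma\in\{0,1\}^m$, whose unit vectors $v_\sigma=\mathbf 1_{V_\sigma}/\sqrt\ell$ satisfy:
\begin{enumerate}
\item[(a)] $\ip{v_\sigma}{v_{\sigma'}}\le\rho$ for $\sigma\ne\sigma'$;
\item[(b)] for every $z\in\R^n$, at most $2/\theta^2$ strings $\sigma$ have $\ip z{v_\sigma}>\theta\|z\|_2$.
\end{enumerate}
\end{lemma}
\begin{proof}
Choose $2^m$ random words of length $\ell=\lceil3m/\rho^2\rceil$ over an alphabet of size $\lceil2/\rho\rceil$. View each word as a set of (position, symbol) pairs. By Hoeffding's inequality, two words agree in more than $\rho\ell$ positions with probability at most $e^{-\rho^2\ell/2}<4^{-m}$. So some choice satisfies (a).

Suppose that $k\geq 1$ strings satisfy the inequality in (b). The sum of their vectors has length more than $k\theta$, by Cauchy--Schwarz, and at most $\sqrt{k+k^2\rho}$, by (a). Hence $k\le2/\theta^2$.
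\qed
\end{proof}

Let $m\ge4$, and assign distinct strings $\tau(j,i)\in\{0,1\}^m$ to the pairs $(j,i)\in[m]^2$. A vector $x=(x_0,y,x^1,\dots,x^m)$ consists of a padding coordinate $x_0$, a selector $y\in\R^n$, and groups $x^j\in\R^n$. Set $N=(m+1)\ell$. Both $N$ and the dimension $u$ are $\Theta(m^2)$.

For $x\ge0$, let $w_j=\|x^j\|_2$ and $b_j=\max_{l>j}w_l$, with $b_m=0$. Define
\begin{align}
\Phi_{j,i}&=\max\Big\{\eta w_j,\ (1+\eta)b_j,\ \max_{\sigma:\,\sigma_i=1}\ip{x^j}{v_\sigma}\Big\},\label{eq:phi}\\
\|x\|&=\max\Big\{x_0/N,\ \|y\|_2,\ \max_{j,i}\big(\ip y{v_{\tau(j,i)}}+\Phi_{j,i}\big)\Big\}.\label{eq:norm1}
\end{align}
For general $x$, apply the definition to the absolute values of the coordinates. The result is built from monotone seminorms by sums and maxima, and it vanishes only at $0$. So it is a monotone norm.

\subsection{An insertion-only algorithm}
The algorithm is given in Fig.~\ref{fig:lead}.

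\begin{figure}[ht]
\begin{framed}
\textbf{FollowLeaders}$(\eps)$
\small
\begin{enumerate}
\item Store $x_0$ and $y$ exactly.
\item\label{step:w} For each group, use an AMS sketch to maintain $\hat w_j$ with $w_j\le\hat w_j\le(1+\min(\eps,\frac\eta{10}))w_j$ at all times. Let $\hat b_j=\max_{l>j}\hat w_l$, with $\hat b_m=0$.
\item\label{step:ip} For each group, keep a second AMS sketch that estimates inner products with unit vectors within $\eps\eta w_j$.
\item Call group $j$ \emph{leading} if $\hat w_j>(1+\frac\eta{10})\hat b_j$. Store exactly the vector $z^j$ of the elements of group $j$ that arrived after the last time at which $j$ was not leading. If $j$ is not leading, then $z^j=0$ and takes no space.
\item On a query, call $\sigma$ a \emph{candidate} for $j$ if $\ip{z^j}{v_\sigma}>\theta\hat w_j$. Evaluate~\eqref{eq:phi} and~\eqref{eq:norm1} using the estimates of Steps~\ref{step:w} and~\ref{step:ip}, with $\sigma$ ranging only over the candidates.
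\end{enumerate}
\end{framed}
\caption{An insertion-only algorithm for the norm~\eqref{eq:norm1}}\label{fig:lead}
\end{figure}

\begin{proposition}
With probability at least $2/3$, \textbf{FollowLeaders} returns $(1\pm\eps)\|x\|$.
\end{proposition}
\begin{proof}
By a union bound over the $m$ groups and the $M$ times, we may assume that Step~\ref{step:w} is always correct. The vector $x^j-z^j$ is the content of group $j$ at the last time it was not leading, which may be time $0$. Since $b_j$ never decreases,
\[\|x^j-z^j\|_2\le(1+\tfrac\eta{10})^2b_j\le(1+\tfrac\eta4)b_j .\]
A string $\sigma$ can affect~\eqref{eq:phi} only if $p=\ip{x^j}{v_\sigma}$ exceeds both $\eta w_j$ and $(1+\eta)b_j$. In that case
\[\ip{z^j}{v_\sigma}\ge p-(1+\tfrac\eta4)b_j\ge p\Big(1-\frac{1+\eta/4}{1+\eta}\Big)\ge\frac{\eta p}2>\frac{\eta^2w_j}2\ge\theta\hat w_j ,\]
so $\sigma$ is a candidate. Restricting~\eqref{eq:phi} to the candidates therefore leaves its value unchanged.

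Since $0\le z^j\le x^j$, every candidate satisfies $\ip{x^j}{v_\sigma}>\theta w_j$. By Lemma~\ref{lem:code}(b), only $O(m)$ pairs $(j,\sigma)$ satisfy this inequality, and they are determined by the stream alone. By a union bound, we may assume that Step~\ref{step:ip} is correct for all of them. Each term used in~\eqref{eq:phi} is then estimated within $\eps\Phi_{j,i}$, because $\Phi_{j,i}\ge\eta w_j$. The remaining terms of~\eqref{eq:norm1} are exact.
\qed
\end{proof}

\smallskip\noindent\textbf{Memory Usage.}
The sketches take $\tilde O(m/\eps^2)$ bits. When Step~\ref{step:w} is correct, the estimates of the leading groups lie in $[1,2M]$, and any two of them differ by a factor of more than $1+\eta/10$. So there are $O(\log M)$ leading groups, and the algorithm may abort if there are more. Each takes $\tilde O(m)$ bits, as does $y$. The total is $\tilde O(\sqrt u/\eps^2)$. Rescaling $\eps$ and the output gives the upper bound of Theorem~\ref{thm:square}.

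\subsection{The sliding window lower bound}
\begin{proposition}
Every $(2-4\eta)$-approximation of~\eqref{eq:norm1} on windows of size $N$ uses $\Omega(m^2)$ bits.
\end{proposition}
\begin{proof}
We reduce from the index problem on $m^2$ bits. Alice holds $\sigma^1,\dots,\sigma^m\in\{0,1\}^m$. For $l=m,m-1,\dots,1$, in this order, she inserts the set $V_{\sigma^l}$ into group $l$. She then sends the memory to Bob, who wants the bit $\sigma^j_i$. He inserts $V_{\tau(j,i)}$ into the selector, followed by $(m-j)\ell$ padding elements. The window now consists of Bob's elements and the groups $1,\dots,j$. In particular $b_j=0$.

If $\sigma^j_i=1$, the pair $(j,i)$ shows that $\|x\|\ge2\sqrt\ell$. Suppose that $\sigma^j_i=0$. By Lemma~\ref{lem:code}(a), the pair $(j,i)$ contributes at most $(1+\eta)\sqrt\ell$, and every other pair contributes at most $(\rho+1+\eta)\sqrt\ell$. The first two terms of~\eqref{eq:norm1} are at most $\sqrt\ell$. Thus $\|x\|\le(1+2\eta)\sqrt\ell$. Since $(2-4\eta)(1+2\eta)<2$, a correct estimate reveals the bit.
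\qed
\end{proof}

\section{Deletions Are Exponentially Harder than Expirations}

In this section we prove Theorem~\ref{thm:turnstile}. The hard inputs contain two copies of an encoded table. One copy is labeled with a row and the other with a column, and the norm reveals the entry that they address. An insertion-only algorithm learns both labels while most of one copy is still to come, and can read the entry from that copy. With deletions, the row can be hidden until both copies have passed. A locally testable code lets us turn this idea into an algorithm that works on \emph{every} input and for every $\eps$.

\subsection{Preliminaries and the norm}
Let $r$ be even, let $d=r^2$, and let $q$ be a prime in $[c_1d,2c_1d]$, for a large absolute constant $c_1\ge100$. Let $P=\F_q^r$. In this section, \emph{polynomial} means polynomial of total degree at most $d$. The distance between two functions is the fraction of points on which they differ. Distinct polynomials are at distance at least $1-d/q\ge0.99$.

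For $w:P\to\F_q$, let $\Delta(w)$ be the expected distance of $z\mapsto w(p+zv)$ from the nearest univariate polynomial, for uniform $p,v\in P$. Clearly $\Delta(w)$ is at most the distance of $w$ from any polynomial. The low-degree test gives a converse.

\begin{theorem}[Friedl and Sudan~\cite{FS95}]
If $c_1$ is large enough and $\Delta(w)\le1/10$, then $w$ is within distance $2\Delta(w)$ of a polynomial.
\end{theorem}

We use two standard procedures, which read $w$ only on lines chosen in advance.

\emph{The tester} estimates $\Delta(w)$ within $1/200$ from $O(1)$ random lines, and accepts if the estimate is at most $3/200$. With probability $0.99$, it accepts if $w$ is within $1/100$ of a polynomial, and rejects if $w$ is not within $1/25$ of any.

\emph{The corrector} computes $g(p)$ for a given point $p$, provided that $w$ is within $1/25$ of the polynomial $g$. On a random line through $p$, the expected fraction of errors is at most $1/25+1/q\le1/20$. With probability at least $4/5$ it is below $1/4$, and then the nearest univariate polynomial is the restriction of $g$. A majority over $O(\log\frac1\delta)$ lines fails with probability at most $\delta$.

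\smallskip
Let $\Gamma=\{0,\dots,r-1\}^{r/2}$ and $n=|\Gamma|$, and view $\Gamma\times\Gamma$ as a subset of $P$. By interpolation, every table $G:\Gamma\times\Gamma\to\{0,1\}$ extends to a unique polynomial of degree less than $r$ in each variable, which we also call $G$.

An element of the stream is a tuple $(s,a,p,b)$, with a \emph{side} $s\in\{1,2\}$, a \emph{label} $a\in\Gamma$, a \emph{point} $p\in P$ and a \emph{value} $b\in\F_q$. Thus $u=2nq^{r+1}$, which gives $n=u^{1/5-o(1)}$ and $q=O(\log^2u)$. For a polynomial $g$ and labels $a_1,a_2$, define the \emph{pattern}
\[F(g,a_1,a_2)=\{(s,a_s,p,g(p)) : s\in\{1,2\},\ p\in P\}.\]
For $x\in\R^u$, write $x[F]=\sum_{i\in F}|x_i|$ and $m_{s,p}=\sum_{a,b}|x_{s,a,p,b}|$, and let $\mu=(2|P|\sum_{s,p}m_{s,p}^2)^{1/2}$. By Cauchy--Schwarz, $x[F]\le\|x\|_1\le\mu$. With $\eta=10^{-7}$, define
\begin{equation}\label{eq:norm2}
\|x\|=\max\Big\{(1-\eta)\mu,\ \max_{g,a_1,a_2:\ g(a_1,a_2)=1}x[F(g,a_1,a_2)]\Big\}.
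\end{equation}
This is the maximum of a monotone norm and monotone seminorms, so it is a monotone norm.

\subsection{An insertion-only algorithm}
The \emph{word} of a stream maps each point $p$ to the most frequent value among the elements with point $p$, with ties broken in a fixed order. Its entry at a point chosen in advance can be computed with $q$ counters. The algorithm is given in Fig.~\ref{fig:address}.

\begin{figure}[ht]
\begin{framed}
\textbf{FollowAddress}$(\eps)$
\small
\begin{enumerate}
\item Compute $\hat\mu=(1\pm\eps)\mu$ with an AMS sketch of the pairs $(s,p)$.
\item Run the majority algorithm on the labels of each side. Let $\hat a_1,\hat a_2$ be its candidates.
\item Run the tester on the word $w$ of the whole stream.
\item\label{step:sample} Choose $O(\eps^{-2})$ independent uniform points in advance. For each such $p$, run the corrector on $w$ at $p$ to obtain a value $\hat g(p)$, and keep a Misra--Gries summary, with accuracy $\eps$, of the elements with point $p$. Use the summary to estimate $|P|\sum_sx_{s,\hat a_s,p,\hat g(p)}$. Let $\hat X$ be the average of these estimates.
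\item\label{step:restart} Run another corrector at the point $(\hat a_1,\hat a_2)$. Whenever an element changes this pair, restart the corrector with empty counters, beginning with that element. This corrector thus reads the word $w'$ of a suffix of the stream.
\item If the tester accepts and Step~\ref{step:restart} returns $1$, output $\max\{(1-\eta)\hat\mu,\hat X\}$. Otherwise output $(1-\eta)\hat\mu$.
\end{enumerate}
\end{framed}
\caption{An insertion-only algorithm for the norm~\eqref{eq:norm2}}\label{fig:address}
\end{figure}

Fix a stream of length $T\ge1$. The candidates $\hat a_1,\hat a_2$ and the words $w,w'$ are deterministic functions of it. Call a pattern $F$ \emph{dominant} if $x[F]\ge(1-\eta)\mu$.

\begin{lemma}\label{lem:dominant}
If $F=F(g,a_1,a_2)$ is dominant, then at the end of the stream $(\hat a_1,\hat a_2)=(a_1,a_2)$, and both $w$ and $w'$ are within $1/100$ of $g$.
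\end{lemma}
\begin{proof}
Since $(1-\eta)\mu\le x[F]\le T\le\mu$, at most $\eta T$ elements lie outside $F$, and $\mu\le T/(1-\eta)$. By Cauchy--Schwarz,
\begin{equation}\label{eq:flat}
\sum_{s,p}\Big|m_{s,p}-\frac T{2|P|}\Big|\le\sqrt{\mu^2-T^2}\le2\sqrt\eta\,T .
\end{equation}
In particular, each side receives more than $2\eta T$ elements. Let $T_0$ be the first time at which both sides have done so, and let $s$ be the side of the element at time $T_0$. At most $2\eta T$ elements of side $s$ arrive before $T_0$.

From time $T_0$ on, $a_1$ and $a_2$ are strict majorities on their sides, so they are the candidates. The last restart therefore happens no later than $T_0$. It remains to show that the word of any suffix that starts no later than $T_0$ is within $1/100$ of $g$.

Let $l_p$ count the elements of side $s$ and point $p$ that precede the suffix. Let $o_p$ count the elements with point $p$ that lie outside $F$. Then $\sum_pl_p\le2\eta T$ and $\sum_po_p\le\eta T$. Within the suffix, the value $g(p)$ occurs at $p$ at least $m_{s,p}-l_p-o_p$ times, and any other value occurs at most $o_p$ times. So the word can be wrong at $p$ only if $m_{s,p}\le l_p+2o_p$. Summing over the set $B$ of such points and using~\eqref{eq:flat},
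\[|B|\,\frac T{2|P|}\le2\sqrt\eta\,T+4\eta T\le6\sqrt\eta\,T .\]
Hence $|B|/|P|\le12\sqrt\eta<1/100$.
\qed
\end{proof}

\begin{proposition}
With probability at least $2/3$, \textbf{FollowAddress} returns $(1\pm O(\eps))\|x\|$.
\end{proposition}
\begin{proof}
We allow failure probability $1/100$ for each of the AMS sketch, the tester, the correctors of Step~\ref{step:sample} together, and the corrector of Step~\ref{step:restart}. Since $\|x\|\ge(1-\eta)\mu$, an additive error of $O(\eps)\mu$ suffices.

Suppose that $w$ is not within $1/25$ of a polynomial. Then the tester rejects. By Lemma~\ref{lem:dominant} no pattern is dominant, so $\|x\|=(1-\eta)\mu$ and the output is correct.

Otherwise let $g$ be the unique polynomial within $1/25$ of $w$, and put $F=F(g,\hat a_1,\hat a_2)$. For a uniform point $p$, the variable $Z=|P|\sum_sx_{s,\hat a_s,p,g(p)}$ satisfies
\[\mathbb E Z=x[F],\qquad\mathbb EZ^2\le|P|\sum_p(m_{1,p}+m_{2,p})^2\le\mu^2 .\]
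The summary estimates $Z$ within $2\eps|P|(m_{1,p}+m_{2,p})$, which has expectation $2\eps T\le2\eps\mu$. By the inequalities of Chebyshev and Markov, $\hat X=x[F]\pm O(\eps)\mu$, except with a further probability of $1/50$.

By Lemma~\ref{lem:dominant}, no pattern other than $F$ can be dominant. If $F$ is not dominant, then $\|x\|=(1-\eta)\mu>x[F]$, and both possible outputs are correct. If $F$ is dominant, then $\|x\|$ equals $x[F]$ when $g(\hat a_1,\hat a_2)=1$, and $(1-\eta)\mu$ otherwise. In this case the lemma shows that the tester accepts and that Step~\ref{step:restart} returns $g(\hat a_1,\hat a_2)$. So the output is again correct.
\qed
\end{proof}

\smallskip\noindent\textbf{Memory Usage.}
The algorithm reads $\tilde O(\eps^{-2})$ lines with $q^2=O(\log^4u)$ counters each. The summaries have $O(\eps^{-3})$ counters in total. So the memory is $\tilde O(\eps^{-3})$ bits. Theorem~\ref{thm:main} then gives a sliding window algorithm with $\tilde O(\eps^{-8})$ bits. This proves the upper bounds of Theorem~\ref{thm:turnstile}.

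\subsection{The turnstile lower bound}
\begin{proposition}
Every turnstile $(1+\eta)$-approximation of~\eqref{eq:norm2} uses $\Omega(n)$ bits, even on streams of length at most $u$ whose frequencies stay in $\{0,1\}$.
\end{proposition}
\begin{proof}
Choose independent uniform tables $G_a:\Gamma\times\Gamma\to\{0,1\}$ for $a\in\Gamma$, and independent uniform labels $i,j$. The stream has three phases, of total length $2n|P|\le u$.
\begin{enumerate}
\item Insert $(1,a,p,G_a(p))$ for all $a$ and $p$.
\item Insert $(2,j,p,G_i(p))$ for all $p$.
\item Delete $(1,a,p,G_a(p))$ for all $a\ne i$ and all $p$.
\end{enumerate}
The final vector is the indicator of $F(G_i,i,j)$, and $\mu=2|P|$. Any other pattern has a different label or a different polynomial, so it meets this one in at most $|P|$ elements. The norm is therefore $2|P|$ if $G_i(i,j)=1$, and $(1-\eta)2|P|$ otherwise. A $(1+\eta)$-approximation thus determines $G_i(i,j)$.

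Suppose that the algorithm uses $S\le n/10^4$ bits. Fix its coins so that it is correct with probability at least $2/3$ on this distribution. Let $Q$ be its state after Phase~1. The tables are independent, so $\sum_aI(Q;G_a)\le S$. By Pinsker's inequality and concavity, the total variation distance between $(Q,G_i)$ and the product of its marginals is at most $\sqrt{S/n}\le1/100$, on average over $i$.

We construct a simultaneous protocol. Alice holds a table $G$ and the label $i$. Bob holds $G$ and $j$. A referee, who knows $i$ and $j$, must output $G(i,j)$. All three see a state $Q$ and a list of $J=2^{S+7}$ independent uniform $(n-1)$-tuples of tables.
\begin{itemize}
\item Alice finds the first tuple in the list for which Phase~1 ends in state $Q$, when $G_i=G$ and the tuple supplies the other tables. She sends its position, or an arbitrary position if there is no such tuple.
\item Bob runs Phase~2 from state $Q$ with the table $G$, and sends the resulting state. He does not need $i$ for this.
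\item The referee runs Phase~3 from Bob's state with Alice's tuple, and answers as the algorithm does.
\end{itemize}

First suppose that, given $i$, the pair $(Q,G)$ is distributed as $(Q,G_i)$ is in the stream. Condition on $i$ and $G$, and let $\pi_Q$ be the probability of state $Q$. Alice finds no tuple with probability
\[\sum_Q\pi_Q(1-\pi_Q)^J\le2^S/J<1/100 .\]
When she finds one, it is uniform among the tuples consistent with $Q$ and $G$. This is exactly the conditional distribution of the other tables in the stream. So the referee is correct with probability at least $2/3-1/100$.

Now draw $Q$ from its marginal distribution, independently of $G$. This changes the success probability by at most $1/100$, so it remains above $0.6$. The state $Q$ and the list are now independent of $(G,i,j)$, and we fix them so as to preserve this probability.

We finish with the counting argument used for addressing functions~\cite{BGKL03}. Given $G$, write down Alice's messages for all $i$ and Bob's messages for all $j$. These $n(2S+7)$ bits predict all $n^2$ entries of the uniform table $G$ with average error at most $0.4$. By Fano's inequality and the concavity of the binary entropy $H$,
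\[n(2S+7)\ge(1-H(0.4))\,n^2>n^2/50 .\]
For large $n$, this contradicts $S\le n/10^4$.
\qed
\end{proof}

\section{Conclusions}
For monotone norms and constant approximation factors, the insertion-only and sliding window models are equivalent up to a square in memory. The square is necessary for factors below $2$. The turnstile model can be exponentially harder than both.

Two questions remain. We have not determined the best dependence on $D$ and $\eps$ in Theorem~\ref{thm:main}, which matters when $D$ is polynomially large. Also, Theorem~\ref{thm:turnstile} separates the models only for a factor close to $1$, and we do not know whether such a separation exists for every constant factor.

\appendix
\section*{Appendix}
\section{The Three Conditions Are Needed}\label{app:axioms}

\begin{proposition}
For each of the conditions (i)--(iii) of Definition~\ref{def:normlike}, there is a function that satisfies the other two, can be computed exactly with $O(\log(uM))$ bits on insertion-only streams, and needs $\Omega(N)$ bits on sliding windows for any approximation factor below $2$. Here $u=O(N)$.
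\end{proposition}
\begin{proof}
Take the elements $a_1,\dots,a_m,b_1,\dots,b_m$ and $\bot$. Let $\chi(x)=1$ if $x$ contains some $a_i$ and $b_j$ with $i\ge j$, and let $\chi(x)=0$ otherwise. To compute $\chi$, it suffices to keep the largest $i$ and the smallest $j$ seen. The function that equals $1+\chi(x)$ for $x\ne0$ satisfies (i) and (ii). The function $(1+\chi(x))\|x\|_1$ satisfies (i) and (iii).

Let $N=m+1$. Alice holds $\sigma\in\{0,1\}^m$. For $i=m,\dots,1$, she inserts $a_i$ if $\sigma_i=1$, and $\bot$ otherwise. Bob appends $b_j$ and $m-j$ copies of $\bot$. The window then has $\chi=\sigma_j$, so approximating either function solves the index problem.

Finally, let $N=2m$. The function $N|x_1-x_2|+x_1+x_2$ satisfies (ii) and (iii). Its hardness is essentially that of sums with negative terms, noted in~\cite{DGIM02}. Alice inserts $m$ symbols from $\{1,2\}$. Bob knows the last $j-1$ of them and wants the preceding one. He appends the opposites of the symbols he knows, one symbol $1$, and $m-j$ pairs $1,2$. The window has value $3N$ if the wanted symbol is $1$, and $N$ otherwise. This again solves the index problem.
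\qed
\end{proof}

\end{document}
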